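\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bits}{\{0,1\}}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sens}{\operatorname{sens}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.25em,itemsep=0.2em}
\allowdisplaybreaks

\title{Near-Isoperimetric Boundary Implies\\ Narrow DNF Covering}
\author{Claude}
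\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Kahn and Kalai (\emph{Combin. Probab. Comput.} 16
(2007)) that an increasing family of $p$-biased measure $\alpha\le1/2$ and
relative boundary $O(\alpha\log(1/\alpha))$ has a density increment on a
positive subcube of codimension $O(\log(1/\alpha))$. More generally, let the
relative boundary be $M\alpha$. For all $p\in(0,1)$ and $\lambda\ge1$, the
family has density at least $e^{-M/\lambda}$ on a positive subcube of
codimension $e^{O(\lambda)}M$, and this trade-off is optimal. Terms with this
density guarantee form a monotone DNF of width $O_{\lambda,\varepsilon}(M)$
covering all but an $\varepsilon$ fraction of the family. For fixed $p$, we
also obtain a covering DNF of measure at most $e^{M/\lambda}\alpha$. The
narrow-DNF theorems of Liu--Meng and Filmus--Minzer thus have counterparts for
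arbitrarily small families, in which the width is linear in $M$.
\end{abstract}

\section{Introduction}

An isoperimetric inequality bounds the boundary of a set from below. The
associated inverse problem asks for a description of the sets that come within
a constant factor of the bound. In the biased discrete cube, this problem has
recently been solved for increasing sets of constant measure. We study
increasing sets whose measure may be arbitrarily small.

Identify $x\in\bits^n$ with a subset of $[n]$. Let $\mu_p^n$ be the product
measure in which each bit is one with probability $p$, and write $\Pr_p$ and
$\E_p$ for the corresponding probability and expectation. Logarithms are
natural. For $T\subseteq[n]$, put $f_T(x)=f(x\cup T)$, so that $\E_pf_T$ is the
density of $f$ on the subcube defined by the positive term
$\bigwedge_{i\in T}x_i$. A DNF is \emph{monotone} if all its terms are
positive, and its \emph{width} is the size of its largest term.

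For $f:\bits^n\to\bits$, let $\sens_f(x)$ count the neighbors of $x$ at which
$f$ differs from $f(x)$. The total resampling influence is
$I_p(f)=2p(1-p)\E_p[\sens_f]$, and the \emph{relative boundary} is
$p\E_p[\sens_f]$. We always assume $\alpha=\E_pf>0$, and we define
\[
 M=M_p(f)=\frac{p\,\E_p[\sens_f]}{\alpha}.
\]
If $f$ is increasing, then $M=d\log\alpha/d\log p$ by the Margulis--Russo
identity.

Liu and Meng \cite{LM} proved a conjecture of Friedgut \cite{Friedgut1999}: for
$p\le1/2$, an increasing $f$ with $I_p(f)\le K$ is $\varepsilon$-close to a
monotone DNF of width $\exp(O((K+1)^2/\varepsilon^2))$. Filmus and Minzer
\cite{FM} reduced the width to the optimal $\exp(O((K+1)/\varepsilon))$. When
$\alpha\le\varepsilon$, the zero function already satisfies these conclusions.
Kahn and Kalai proposed that small families should have structure under the
hypothesis $M=O(\log(1/\alpha))$. The following is part (a) of
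\cite[Conjecture~6]{KK}, in the numbering of the arXiv version. We make
explicit that $\alpha$ must be bounded away from one.

\begin{conjecture}[Kahn--Kalai isoperimetric conjecture]\label{conj:kk}
For every $L\ge1$ there are $L',\delta>0$ such that, for all $n$ and
$p\in(0,1)$, every increasing $f:\bits^n\to\bits$ with $\alpha\le1/2$ and
$M\le L\log(1/\alpha)$ admits a set $T$ with
\[
 |T|\le L'\log(1/\alpha),\qquad \E_pf_T\ge(1+\delta)\alpha.
\]
\end{conjecture}

Part (b) of the same conjecture asks for a monotone DNF of width
$O_L(\log(1/\alpha))$ with error $o(\alpha)$. Keller and Lifshitz \cite{KL}
disproved it: small relative error can require width exponential in $M$. We
show that linear width becomes possible when errors are measured on the
logarithmic scale.

\begin{theorem}[Narrow-DNF covering]\label{thm:main}
For an absolute constant $C$, all $p\in(0,1)$, $\lambda\ge1$ and
$0<\varepsilon<1$, and every increasing $f:\bits^n\to\bits$, the following
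hold.
\begin{enumerate}
\item Some $T\subseteq[n]$ satisfies $|T|\le e^{C\lambda}M$ and
$\E_pf_T\ge e^{-M/\lambda}$.
\item There is a monotone DNF $h$ of width at most
$\exp((2\lambda/\varepsilon)^C)\,M$ such that
$\Pr_p[h=0\mid f=1]\le\varepsilon$ and every term $T$ of $h$ satisfies
$\E_pf_T\ge e^{-M/\lambda}$.
\end{enumerate}
\end{theorem}

At any fixed bias, we can also bound the measure of the cover. Here $f$ is
arbitrary, and the DNF may contain negated variables.

\begin{theorem}[Two-sided covering]\label{thm:dense}
Let $0<p\le1/2$, $\lambda\ge1$ and $0<\varepsilon<1$. For every
$f:\bits^n\to\bits$ there is a DNF $h$ of width at most
$\exp(C\lambda/(p^2\varepsilon))\,M$, with $C$ absolute, such that
\[
 \Pr_p[h=0\mid f=1]\le\varepsilon,\qquad \Pr_p[h=1]\le e^{M/\lambda}\alpha.
\]
\end{theorem}

Suppose $M\le L\log(1/\alpha)$, and take $\lambda=L/\eta$ with $0<\eta<1$.
Theorem~\ref{thm:main} then raises the density from $\alpha$ to $\alpha^\eta$
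by fixing $e^{O(L/\eta)}\log(1/\alpha)$ coordinates. The case $\eta=1/2$ proves
Conjecture~\ref{conj:kk}. For fixed $p$, Theorem~\ref{thm:dense} gives a valid
replacement for part (b): a DNF of width $O(\log(1/\alpha))$ and measure at
most $\alpha^{1-\eta}$ covers most of $f$. The dependence $e^{O(\lambda)}M$ is
optimal in Theorems~\ref{thm:main}(i) and~\ref{thm:dense}
(Remark~\ref{rem:sharp}). We do not claim that the exponent in
Theorem~\ref{thm:main}(ii) is optimal, and we do not prove a two-sided bound
that is uniform as $p\to0$.

\paragraph{The gap after global hypercontractivity.}
The closest earlier result is due to Keevash, Lifshitz, Long, and Minzer
\cite{KLLM}. They find $O(M)$ coordinates whose restriction has density
$e^{-O(M)}$. The constant in the exponent is fixed. Their bound is therefore
smaller than $\alpha$ when $M$ is a large multiple of $\log(1/\alpha)$.
Conjecture~\ref{conj:kk} calls for an arbitrarily small constant in the
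exponent, with the number of fixed coordinates still linear in $M$. The Fourier
arguments of \cite{Friedgut1998,Hatami,FM} lose a factor exponential in the
degree, which is now of order $M$.

\paragraph{Proof architecture.}
We represent a biased input as $Y_\xi$, where $Y$ contains $d$ independent
copies of each bit and $\xi$ selects one copy in each row. The argument then
has four steps:
\[
 f\xrightarrow{\text{extremal density}}g
 \xrightarrow{\text{sampling}}S
 \xrightarrow{\text{prediction}}J
 \xrightarrow{\text{recursion}}T.
\]
First, a variational argument reduces the problem to \emph{cohesive} densities.
These cannot be split into pieces of much larger entropy without creating a
proportional amount of boundary. Second, we sample coordinates according to
their contribution to the entropy of $\xi$. A martingale estimate shows that
revealing the sample creates little boundary. By cohesion, the sample can be
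predicted from a ratio of polynomials in $Y$ with nonnegative coefficients.

Third, we take the union $J$ of $e^{O(\lambda)}$ independent predictions.
Outside $J$, the selector $\xi$ is nearly uniform. Moreover, revealing $J$
tilts the remaining bits of $Y$ downward, because the common denominator of the
predictions is increasing. Finally, averaging over $\xi$ smooths the test
function enough that we can raise it to a large power. This returns us to the
original inequality with a coefficient below one, and we iterate.

\paragraph{Relation to prior work.}
For sets of constant measure, density increments and pseudo-junta
approximations go back to Bourgain \cite[Appendix]{Friedgut1999} and Hatami
\cite{Hatami}. On the uniform cube, Keller and Lifshitz \cite{KL} and Keevash
and Long \cite{KeevashLong} approximate small sets by unions of subcubes. Their
bounds depend on the additive excess over the isoperimetric minimum, and under
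the hypothesis of Conjecture~\ref{conj:kk} the width in \cite{KL} is polynomial
in $1/\alpha$. Several of our tools have earlier sources. Combining martingale
increments with a logarithmic Sobolev inequality is the method of Falik and
Samorodnitsky \cite{FS}. The representation $Y_\xi$ is a variant of the
symmetrization and random-restriction reductions to constant bias. Passing to
an extremal piece is familiar from expander decompositions. The first two
lemmas of Section~\ref{sec:global} are forms of global hypercontractivity
\cite{KLLM,KLM}, and the third uses an averaging analogue of the shifts in
\cite{LM}. The new ingredients are the localization theorem of
Section~\ref{sec:local} and the recursion built on it.

\section{Global functions and energy}\label{sec:global}

We assume $p\le1/2$ until the high-bias reduction in Section~\ref{sec:end}. The
letter $C$ denotes absolute constants. Fix a parameter $\Lambda\ge8$, and set
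\[
 q=2-1/\log\Lambda\in[3/2,2),\qquad\text{so that}\qquad
 \Lambda^{-q/2}=\sqrt e/\Lambda.
\]
A \emph{density} on a finite probability space is a function $g\ge0$ with
$\E g=1$, and $\E_g$ is expectation under the law it defines. We write $\KL$,
$\TV$ and $I(\,\cdot\,;\cdot\,)$ for relative entropy, total variation distance
and mutual information. We often use the Gibbs inequality
$\E_P\log\psi\le\KL(P\|Q)+\log\E_Q\psi$.

For $a,b\ge0$, let $\Psi(a,b)=(a-b)_+^q/(a+b)^{q-1}$, with $\Psi(0,0)=0$. This
function is convex, homogeneous of degree one, and nonincreasing in $b$. On a
finite product space, let $\omega^{(c)}$ be $\omega$ with coordinate $c$
resampled. The \emph{energy} of $g\ge0$ is
\[
 \cE(g)=\sum_c\cE_c(g),\qquad
 \cE_c(g)=\E\,\Psi\bigl(g(\omega),g(\omega^{(c)})\bigr).
\]
If $c$ is a $p$-biased bit, we also use the one-sided energy
\[
 \cE_c^+(g)=p(1-p)\,\E\,\Psi\bigl(g(\omega^{c\leftarrow1}),
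 g(\omega^{c\leftarrow0})\bigr)\le\cE_c(g).
\]
On the biased cube, put $\cE^+=\sum_c\cE^+_c$. For Boolean $f$,
\begin{equation}\label{eq:boolean}
 \cE(f/\alpha)=(1-p)M\le M.
\end{equation}

Call $\phi:\bits^n\to[0,\infty)$ \emph{$\delta$-global} if
$\E_p\phi_T\le e^{\delta|T|}$ for every $T$, including $T=\emptyset$. For
$Y\in\bits^{[n]\times[d]}$ and $\xi\in[d]^n$, write
\[
 Y_\xi=(Y_{i,\xi_i})_{i\in[n]},\qquad
 v_\phi(Y)=d^{-n}\sum_\xi\sqrt{\phi(Y_\xi)}.
\]
The next two lemmas are proved in Appendix~\ref{app:global}.

\begin{lemma}[Logarithmic Sobolev inequality]\label{lem:lsi}
If $\phi$ is $1$-global, then $\E_g\log\phi\le3\cE(g)$ for every density $g$.
\end{lemma}

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $k\ge2$ be even, $d=250k^3$, and $0\le\delta\le2$. If $\phi$ is increasing
and $\delta$-global, then $v_\phi^k$ is increasing and
$\min\{1,k\delta\}$-global.
\end{lemma}

For $0\le\delta\le1$, let $\gamma(\delta)\in[0,3]$ be the least constant such
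that $\E_g\log\phi\le\gamma(\delta)\cE(g)$ holds in every dimension, for all
densities $g$ and all \emph{increasing} $\delta$-global $\phi$.

\begin{lemma}[One-sided energy suffices]\label{lem:one-sided}
For all such $g$ and $\phi$, we have
$\E_g\log\phi\le\gamma(\delta)\cE^+(g)$.
\end{lemma}

\begin{proof}
Fix $i$. On each $i$-fiber $(g_0,g_1)$ with $g_0>g_1$, replace both values by
$\bar g=(1-p)g_0+pg_1$. This preserves $\E g$ and $\cE_i^+$, and it does not
decrease $\E_g\log\phi$. It also preserves monotonicity in other coordinates,
since the new values are $\min\{g_0,\bar g\}$ and $\max\{g_1,\bar g\}$.

For $j\ne i$, let $(a_0,a_1)$ and $(b_0,b_1)$ be parallel $i$-fibers at $x_j=1$
and $x_j=0$. We check that $(1-p)\Psi(a_0,b_0)+p\Psi(a_1,b_1)$ does not
increase. If both fibers change, this is Jensen's inequality. If only $a$
changes, move its mass continuously from $a_0$ to $a_1$. During the motion
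$a_1/b_1\le a_0/b_0$, and $\partial_1\Psi(a,b)$ is a nondecreasing function of
$a/b\in[0,\infty]$ by convexity and homogeneity. The derivative along the
motion is therefore nonpositive. If only $b$ changes, use $\partial_2\Psi$ and
$b/a$ in the same way.

Processing all coordinates gives an increasing density $g'$ with
$\E_{g'}\log\phi\ge\E_g\log\phi$ and $\cE(g')=\cE^+(g')\le\cE^+(g)$.
\end{proof}

\section{Controlled localization of entropy}\label{sec:local}

We treat two product spaces together, writing their points as $\omega=(Y,\xi)$
and the base law of $\xi_i$ as $u$. In the \emph{lifted space},
$Y\sim\mu_p^{[n]\times[d]}$ and $u$ is uniform on $[d]$, with $d\ge2$. In the
\emph{plain space}, $Y$ has no coordinates, $u=\mu_p$, and $d=1/p$. In both
cases every atom of $u$ has mass at least $1/d$.

Let $\omega$ have density $g$. For a collection $\cG$ of random variables, put
$D_i(\cG)=\KL(\law(\xi_i\mid\cG)\,\|\,u)$. Convexity gives
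$D_i(\cG)\le\E[D_i(\cG')\mid\cG]$ whenever $\cG'$ determines $\cG$. For any law
$P$, and any set $\cG$ of coordinates other than $\xi_i$,
\begin{equation}\label{eq:tv}
 \KL(P\|u)\le4d\TV(P,u)^2,\qquad
 \E_g\TV\bigl(\law(\xi_i\mid\cG),u\bigr)^q\le\cE_{\xi_i}(g).
\end{equation}
The first bound follows from $\KL\le\chi^2$. For the second, convexity reduces
us to a single normalized fiber. There, with $a,b\sim u$ independent, the
distance is at most
$\E\bigl[\frac{g(a)+g(b)}2\cdot\frac{|g(a)-g(b)|}{g(a)+g(b)}\bigr]$, and
Jensen's inequality applies.

A \emph{channel} is a finite-valued random variable $Z$ jointly distributed
with $\omega$. Put $g^z=g\cdot\Pr[Z=z\mid\omega]$. For a functional $F$ of
densities, let $F(g\mid Z)=\sum_z\Pr[Z=z]\,F(g^z/\E g^z)$. In particular,
$\cE(g\mid Z)=\sum_z\cE(g^z)$, and \eqref{eq:tv} gives
\begin{equation}\label{eq:full}
 \E\sum_iD_i(Y,Z,\xi_{-i})\le4d\,\cE(g\mid Z).
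\end{equation}

\paragraph{Cohesive densities.}
An \emph{admissible polynomial} is a function
\[
 W(Y)=\sum_Tw_T\,(ep)^{-|T|}\one[T\subseteq Y],
\]
where $w$ is a probability vector on sets of coordinates of $Y$. Define
\[
 H(g)=\min_W\E_g\log\frac{g}{W},\qquad \Theta(g)=\cE(g)-\frac{H(g)}{12d},
\]
with the minimum over admissible $W$. In the plain space, $H(g)=\E_g\log g$. We
call $g$ \emph{cohesive} if $\Theta(g\mid Z)\ge\Theta(g)$ for every channel
$Z$.

\begin{lemma}[Reduction to cohesive densities]\label{lem:cohesive}
We have $0\le H\le6d\,\cE$, and hence $\cE/2\le\Theta\le\cE$. If $\phi\ge0$,
$\gamma>0$, and $\E_g\log\phi\le\gamma\cE(g)$ for all cohesive $g$, then
$\E_g\log\phi\le2\gamma\cE(g)$ for all densities $g$.
\end{lemma}

\begin{proof}
Since $\E W\le1$, we have $H\ge0$. Let $\bar g$ be the density of $Y$. The
chain rule and \eqref{eq:tv} give $\E_g\log(g/\bar g)\le4d\,\cE(g)$. Take an
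optimal $w$, and differentiate toward the point mass at $T$. This gives
$\E[(\bar g/W)(ep)^{-|T|}\one[T\subseteq Y]]\le1$, with $0/0=0$. Thus
$\bar g/W$ is $1$-global. By Lemma~\ref{lem:lsi} and convexity,
$\E_g\log(\bar g/W)\le3\cE(\bar g)\le3\cE(g)$. This proves the first claim.

The functional $H$ is upper semicontinuous, being an infimum of continuous
functions indexed by the $w$ with $w_\emptyset>0$. We may assume
$\phi\not\equiv0$. Then $\E_g\log\phi-2\gamma\Theta(g)$ attains its maximum
among densities supported on $\{\phi>0\}$. Its first term is linear in $g$, so
a maximizer is cohesive. The maximum is therefore at most
$\gamma\cE(g)-2\gamma\Theta(g)\le0$.
\end{proof}

\paragraph{The cost of sampling.}
Given an order on $[n]$, let
\[
 P_i(\omega)=\law(\xi_i\mid Y,\xi_{<i}),\qquad
 r_i(\omega)=\TV(P_i(\omega),u)^2,
\]
with $P_i=u$ on null conditionings. By \eqref{eq:tv},
$\E\sum_ir_i\le\E\sum_ir_i^{q/2}\le\cE(g)$. A \emph{sample of rate $\sigma$} is
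a random set which, given $\omega$, contains each $i$ independently with
probability $\sigma r_i(\omega)$.

\begin{lemma}[Sampling cost]\label{lem:cost}
Let $Z$ consist of $N$ samples, independent given $\omega$, with arbitrary
fixed orders and rates at most $\sigma\le1/2$. Then
$\cE(g\mid Z)\le(1+CN\sigma^{q/2})\cE(g)$, where $C$ does not depend on $d$.
\end{lemma}

\begin{proof}
We begin with a Bayes computation. Suppose a sign $B$ has mean $\beta$, and we
observe a variable with law $Q^B$. Write $a=(1+\beta)/2$, $b=(1-\beta)/2$ and
$Q=aQ^++bQ^-$. The posterior mean $\beta'$ satisfies
$\beta'-\beta=2ab(Q^+-Q^-)/Q$. Using $(\sqrt{Q^+}+\sqrt{Q^-})^2\le Q/(ab)$, we
obtain
\begin{align}
 \E(\beta'-\beta)^2&\le(1-\beta^2)\sum\bigl(\sqrt{Q^+}-\sqrt{Q^-}\bigr)^2,
   \label{eq:b2}\\
 \E|\beta'-\beta|&=(1-\beta^2)\TV(Q^+,Q^-),\label{eq:b1}\\
 \E\sqrt{1-\beta'^2}&=\sqrt{1-\beta^2}\sum\sqrt{Q^+Q^-}
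   \le\sqrt{1-\beta^2}\,\bigl(1-\tfrac12\TV(Q^+,Q^-)^2\bigr).\label{eq:bh}
\end{align}

Fix a coordinate $c$. Draw $\omega$ from $g$, resample $c$ from its base law,
and take an independent uniform sign $B$. Set $\omega^B=\omega$ and
$\omega^{-B}=\omega^{(c)}$. Let
\[
 \beta=\E[B\mid\omega^\pm]
 =\frac{g(\omega^+)-g(\omega^-)}{g(\omega^+)+g(\omega^-)},\qquad
 \beta'=\E[B\mid\omega^\pm,Z].
\]
Then $\cE_c(g)=\E|\beta|^q$ and $\cE_c(g\mid Z)=\E|\beta'|^q$. The inequality
$|x+y|^q\le|x|^q+q|x|^{q-1}\operatorname{sgn}(x)y+2|y|^q$ and Jensen's
inequality give
\[
 \cE_c(g\mid Z)-\cE_c(g)
 \le2\,\E\Bigl[\E\bigl[(\beta'-\beta)^2\mid\omega^\pm\bigr]^{q/2}\Bigr].
\]
The sum in \eqref{eq:b2} is subadditive over independent observations. For
Bernoulli laws with means $s,s'\le1/2$, it is at most
$2(\sqrt s-\sqrt{s'})^2$. Each sample therefore contributes at most $2\sigma V$
to the bound on the inner expectation, where, in the order of that sample,
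\[
 V=(1-\beta^2)\sum_it_i^2,\qquad
 t_i=\TV\bigl(P_i(\omega^+),P_i(\omega^-)\bigr).
\]
Since $x\mapsto x^{q/2}$ is subadditive, it remains to prove
$\E V^{q/2}\le C\,\E|\beta|^q$.

Relabel so that the order is the usual one. Let $c=\xi_j$, or put $j=0$ if $c$
belongs to $Y$. Then $t_i=0$ for $i\le j$. For $j\le i\le n$, let $\cF_i$
record the coordinates $Y,\xi_{\le i}$ of both $\omega^+$ and $\omega^-$. Put
$\beta_i=\E[B\mid\cF_i]$ and $\chi_i=\sqrt{1-\beta_i^2}$. For $i>j$, the number
$t_i$ is $\cF_{i-1}$-measurable, and the law of $\xi_i$ given $\cF_{i-1}$ and
$B$ is $P_i(\omega^B)$. Thus \eqref{eq:b1} and \eqref{eq:bh} yield
\[
 e_i:=\E\bigl[|\beta_i-\beta_{i-1}|\bigm|\cF_{i-1}\bigr]=\chi_{i-1}^2t_i,
 \qquad \E[\chi_i\mid\cF_{i-1}]\le\chi_{i-1}(1-t_i^2/2).
\]
Let $\tau$ be the first $i\ge j$ with $|\beta_i|\ge1/2$, or $\infty$ if there
is none. Split $V=V_1+V_2$ according as $i\le\tau$ or $i>\tau$. Then
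$V_1\le2\sum_ie_i^2$. Stein's inequality for conditional expectations
\cite[Chapter~IV]{Stein} and Burkholder's square-function inequality
\cite{Burkholder} give, respectively,
\[
 \Bigl\|\Bigl(\sum_ie_i^2\Bigr)^{1/2}\Bigr\|_q
 \le C\Bigl\|\Bigl(\sum_i(\beta_i-\beta_{i-1})^2\Bigr)^{1/2}\Bigr\|_q
 \le C\|\beta\|_q.
\]
Both hold for every martingale, with constants bounded for $q\in[3/2,2]$. On
$\{\tau<\infty\}$, the supermartingale property of $\chi$ and a telescoping sum
give
\[
 \E[V_2\mid\cF_\tau]
 \le\E\Bigl[\sum_{i>\tau}\chi_{i-1}t_i^2\Bigm|\cF_\tau\Bigr]\le2.
\]
By the inequalities of Jensen and Doob,
$\E V_2^{q/2}\le2\Pr[\tau<\infty]\le8\,\E|\beta|^q$.
\end{proof}

\paragraph{From a sample to a cover.}
We now enlarge a sparse sample to a set that carries nearly all of the weights
$r_i$.

\begin{theorem}[Controlled localization]\label{thm:local}
Let $g$ be cohesive, and fix an order on $[n]$. There is a channel $U$ that
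determines a sample $S$ of rate at most $1/\Lambda$ and a set $J\subseteq[n]$
such that
\begin{enumerate}
\item $g^U=g^S\,h_U(Y)$, where $h_U\ge0$ is nonincreasing in each bit $Y_{i,a}$
with $i\notin J$, and the functions $h_U$ belonging to any one value of $S$
have sum at most one;
\item $I(\xi;U\mid Y)\le Cd\,\cE(g)/\Lambda$;
\item $\E\sum_{i\notin J}r_i\le Cd\,\cE(g)/\Lambda$; and
\item $\E|J|\le Cd\,e^{3\Lambda}\cE(g)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z$ be a sample of rate $\sigma=1/\Lambda$, with conditional law
$P_\omega$. Cohesion and Lemma~\ref{lem:cost} give
\[
 H(g\mid Z)-H(g)\le\eta:=Cd\,\cE(g)/\Lambda.
\]
For each $z$, multiply an optimal polynomial for $g^z/\E g^z$ by $\Pr[Z=z]$,
and write the result as $W_z=\sum_Tw_{z,T}(ep)^{-|T|}\one[T\subseteq Y]$. Then
$W=\sum_zW_z$ is admissible, and $H(g\mid Z)=\E\log(g^Z/W_Z)$. Hence the law
$Q_Y(z)=W_z(Y)/W(Y)$ satisfies
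\begin{equation}\label{eq:predict}
 \E\KL(P_\omega\|Q_Y)=H(g\mid Z)-\E_g\log(g/W)\le\eta.
\end{equation}

\emph{Thinning.} For $0<s<1$, let $\theta_s(S\mid z)$ be the probability of
obtaining $S$ when each element of $z$ is retained independently with
probability $s$. For a law $P$ on sets, let $P^s$ be the thinned law, and put
$\rho_i^P(S)=P^s(S\cup\{i\})/(sP^s(S))$ for $i\notin S$. Direct computation
shows that the original set contains $i$ with conditional probability
$(1-s)\rho_i^P(S)$, given its thinning $S$, and that
\[
 s\frac{d}{ds}P^s(S)=|S|P^s(S)-\sum_{i\notin S}P^s(S\cup\{i\}).
\]
With $\ell(a,b)=a\log(a/b)-a+b\ge0$, summation by parts now gives
\[
 \frac d{ds}\KL(P^s\|Q^s)
 =\sum_SP^s(S)\sum_{i\notin S}\ell\bigl(\rho_i^P(S),\rho_i^Q(S)\bigr).
\]
By \eqref{eq:predict} and data processing,
$0\le\E\KL(P_\omega^s\|Q_Y^s)\le\eta$ for every $s$. The mean value theorem
supplies $s\in[1/4,1/2]$ such that the thinning $S$ of $Z$ satisfies
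\begin{equation}\label{eq:rates}
 \E\sum_{i\notin S}\ell(a_i,b_i)\le4\eta,\qquad
 a_i=\frac{\sigma r_i}{1-s\sigma r_i},\quad b_i=\rho_i^{Q_Y}(S).
\end{equation}
Here $S$ is a sample of rate $s\sigma$, and
$\sigma r_i\le a_i\le2\sigma r_i$.

\emph{Repeated prediction.} Let $W_S^*=\sum_z\theta_s(S\mid z)W_z$, which is
almost surely positive by \eqref{eq:predict}. Given $(\omega,S)$, draw
$R=\lceil e^{3\Lambda}\rceil$ independent pairs $(z_t,T_t)$ from the law
\[
 (z,T)\longmapsto
 \frac{\theta_s(S\mid z)\,w_{z,T}(ep)^{-|T|}\one[T\subseteq Y]}{W_S^*(Y)}.
\]
Let $U$ record $S$ and these pairs. Let $J$ consist of the elements of the
$z_t$ and the indices of all rows meeting some $T_t$. Note that $S\subseteq J$.

Take $h_U$ to be the product of the $R$ displayed probabilities, with $0/0=0$.
Its numerator depends only on rows in $J$, and its denominator is increasing.
This proves (i). The pairs depend on $\omega$ only through $Y$ once $S$ is
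given, so
$I(\xi;U\mid Y)=I(\xi;S\mid Y)\le\E\KL(P^s_\omega\|Q^s_Y)\le\eta$. This proves
(ii).

For (iii), divide the indices $i\notin S$ into three classes. If
$r_i\le e^{-\Lambda}$, then
\[
 r_i\le e^{-\Lambda/(2\log\Lambda)}r_i^{q/2}\le Cr_i^{q/2}/\Lambda,
\]
so these indices contribute at most $C\cE(g)/\Lambda$. This is the step that
requires $q<2$. If $b_i\le e^{-\Lambda}a_i$, then
$\ell(a_i,b_i)\ge(\Lambda-1)\sigma r_i\ge r_i/2$, so these indices contribute
at most $8\eta$. Every other index has $b_i\ge\sigma e^{-2\Lambda}$. Given
$(\omega,S)$, it lies outside $J$ with probability at most
$e^{-Rb_i/2}\le1/\Lambda$. Adding the three contributions proves (iii).

For (iv), first note that $\E|S|\le\cE(g)$. The inequality $\ell(a,b/2)\ge0$
gives $b\le2\ell(a,b)+2a$, so \eqref{eq:rates} implies
$\E|z_1\setminus S|\le Cd\,\cE(g)$. Let $\widetilde W_S$ be $W_S^*$ with
$(ep)^{-|T|}$ replaced by $p^{-|T|}$. Jensen's inequality, applied to
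$e^{|T_1|}$, gives
\[
 \E|T_1|\le\E\log\frac{\widetilde W_S}{W_S^*}
 =\E\log\frac{\widetilde W_S}{g^S}+\E\log\frac{g^S}{W_S^*}.
\]
The first term is nonpositive, because $\sum_S\widetilde W_S$ has mean one
under the base law. By the log-sum inequality, the second is at most
$H(g\mid Z)\le6d\,\cE(g)+\eta$. Summing over the $R$ pairs proves (iv).
\end{proof}

If a channel $U'$ determines $U$, then \eqref{eq:tv}, the triangle inequality,
Pinsker's inequality and the chain rule give
\begin{equation}\label{eq:compare}
 \E\sum_{i\notin J}D_i(Y,U',\xi_{<i})
 \le8d\,\E\sum_{i\notin J}r_i+4d\,I(\xi;U'\mid Y).
\end{equation}
Taking $U'=U$ and writing $J^c=[n]\setminus J$, we obtain
\begin{equation}\label{eq:marginal}
 \E\KL\bigl(\law(\xi_{J^c}\mid Y,U)\,\big\|\,u^{J^c}\bigr)
 \le\E\sum_{i\notin J}D_i(Y,U,\xi_{<i})\le\frac{Cd^2}{\Lambda}\cE(g).
\end{equation}
Lemma~\ref{lem:cost} also gives $\cE(g\mid S)\le C_0\cE(g)$ with $C_0$
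absolute. With a weaker bound, we can condition on $\xi_J$ as well.

\begin{lemma}[Conditional localization]\label{lem:conditional}
For cohesive $g$, there is a channel $U$, determining a channel $S$ and a set
$J$, that satisfies Theorem~\ref{thm:local}(i), the bounds
$\cE(g\mid S)\le C\cE(g)$ and
$\E|J|\le Cd\sqrt\Lambda\,e^{3\Lambda}\cE(g)$, and
\[
 \Delta:=\E\KL\bigl(\law(\xi_{J^c}\mid Y,U,\xi_J)\,\big\|\,u^{J^c}\bigr)
 \le Cd^2\Lambda^{-1/4}\cE(g).
\]
\end{lemma}

\begin{proof}
Let $N=\lfloor\sqrt\Lambda\rfloor$. Given $\omega$, run
Theorem~\ref{thm:local} independently with uniformly random orders
$\pi_0,\ldots,\pi_N$, obtaining $(U_a,S_a,J_a)$. Include $\pi_a$ in both $U_a$
and $S_a$. Put $U=(U_1,\ldots,U_N)$, $S=(S_1,\ldots,S_N)$,
$J=J_1\cup\cdots\cup J_N$, and $U'=(U_0,U)$. Property (i) holds with
$h_U=\prod_{a\ge1}h_{U_a}$, and the size bound is immediate.
Lemma~\ref{lem:cost} gives the energy bound, for $S$ and also for $(S_0,S)$.
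By (i) and \eqref{eq:full}, it follows that
\begin{equation}\label{eq:total}
 \E\sum_iD_i(Y,U',\xi_{-i})\le Cd\,\cE(g).
\end{equation}

Let $<$ refer to $\pi_0$. Convexity gives
\begin{align*}
 X&:=\E\sum_{i\notin J}D_i(Y,U,\pi_0,\xi_{<i})\\
 &\le\E\sum_{i\notin J_0}D_i(Y,U',\xi_{<i})
 +\E\sum_{i\in J_0\setminus J}D_i(Y,U',\xi_{-i}).
\end{align*}
Mutual information is subadditive over conditionally independent channels.
Hence \eqref{eq:compare}, applied for each $\pi_0$, bounds the first sum by
$Cd^2N\cE(g)/\Lambda$. The $N+1$ runs are exchangeable, and the events that $i$
belongs to $J_a$ alone are disjoint. By \eqref{eq:total}, the second sum is at
most $Cd\,\cE(g)/N$. Thus $X\le Cd^2\Lambda^{-1/2}\cE(g)$.

Generate $\pi_0$ from independent uniform times $\tau_i\in[0,1]$. Let
$\eta=\Lambda^{-1/4}$ and $A=\{i:\tau_i\le1-\eta\}$. Fix $(Y,U)$ and the times,
and write $\mathsf D(B)$ for the relative entropy of $\xi_B$ with respect to
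$u^B$. Since $\mathsf D$ is increasing in $B$, the chain rule yields
\begin{align*}
 \mathsf D([n])-\mathsf D(J)
 &\le\mathsf D([n])-\mathsf D(A)+\mathsf D(A)-\mathsf D(A\cap J)\\
 &\le\sum_{i\notin A}\E D_i(\xi_{-i})
   +\sum_{i\notin J}\E D_i(\xi_{A\setminus\{i\}}).
\end{align*}
The left side averages to $\Delta$. By \eqref{eq:total}, the first sum averages
to at most $Cd\eta\,\cE(g)$. The event $\tau_i>1-\eta$ is independent of
$A\setminus\{i\}$, and on this event all of $A\setminus\{i\}$ precedes $i$. The
second sum therefore averages to at most $X/\eta$.
\end{proof}

\paragraph{The remaining rows.}
In the lifted space, write $Y_J$ for the rows indexed by $J$.

\begin{lemma}[Testing the remaining rows]\label{lem:rows}
Suppose $U,S,J$ satisfy Theorem~\ref{thm:local}(i), and let $\delta\le1$. For
each value of $(U,Y_J,\xi)$, choose an increasing $\delta$-global function $V$
on $\bits^{J^c\times[d]}$. Then
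$\E\log V(Y_{J^c})\le\gamma(\delta)\,\cE(g\mid S)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:one-sided} conditionally on $(U,Y_J,\xi)$. By homogeneity,
the expected one-sided energy of the conditional density is
$\sum_U\sum_{c\in J^c\times[d]}\cE_c^+(g^U)$. On an edge in such a direction
$c$, denote the upper and lower values by subscripts $1$ and $0$. Since
$h_{U,0}\ge h_{U,1}$,
\[
 \Psi(g^S_1h_{U,1},\,g^S_0h_{U,0})\le h_{U,1}\Psi(g_1^S,g_0^S).
\]
Summing over $U$, then over edges, bounds the expected energy by
$\cE(g\mid S)$.
\end{proof}

\section{Positive terms and completion of the proofs}\label{sec:end}

A density $g$ on the biased cube lifts to the density $g(Y_\xi)$. The $d$ bits
in row $i$ contribute $\cE_i(g)$ in total to its energy, and $\xi_i$
contributes $(1-1/d)\cE_i(g)$. Lifting therefore at most doubles the energy.
Together with Lemma~\ref{lem:cohesive}, this gives the following implication
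for $\gamma>0$:
\begin{equation}\label{eq:lift}
\begin{gathered}
 \E_g\log\phi(Y_\xi)\le\gamma\cE(g)\ \text{ for all cohesive $g$ on the lifted
 space}\\
 \Longrightarrow\quad
 \E_g\log\phi\le4\gamma\cE(g)\ \text{ for all densities $g$ on the cube.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) for $p\le1/2$]
Fix an even constant $k\ge16C_0$, and let $d=250k^3$. Let $\phi$ be increasing
and $\delta$-global, where $k\delta\le1$. For a cohesive density $g$ on the
lifted space, take $U,S,J$ from Theorem~\ref{thm:local}. The function
\[
 \psi(y)=e^{-\delta|J|}\phi(y\cup J),\qquad y\subseteq J^c,
\]
is increasing and $\delta$-global, and
$\phi(Y_\xi)\le e^{\delta|J|}\psi(Y_\xi\setminus J)$. Apply the Gibbs
inequality to $\sqrt\psi$, conditionally on $(Y,U)$. By \eqref{eq:marginal},
\[
 \E_g\log\phi(Y_\xi)
 \le\delta\,\E|J|+\frac{Cd^2}{\Lambda}\cE(g)
 +\frac2k\,\E\log v_\psi^k(Y_{J^c}).
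\]
Lemmas~\ref{lem:smooth} and~\ref{lem:rows} bound the last term by
$(2C_0/k)\gamma(k\delta)\cE(g)$. Since $d$ is an absolute constant,
\eqref{eq:lift} gives the recursion
\[
 \gamma(\delta)\le C\delta e^{3\Lambda}+\frac C\Lambda+\frac12\gamma(k\delta).
\]
Apply it $t=\lceil\log_2\Lambda\rceil$ times, starting from
$\delta=k^{-t}e^{-4\Lambda}$ and ending with the bound $\gamma\le3$. For an
absolute constant $C_1\ge8$, we obtain
\[
 \gamma(\delta)\le C_1/\Lambda,\qquad \delta\ge e^{-C_1\Lambda}.
\]

Now take $\Lambda=C_1\lambda$ and $\Gamma=\max_Te^{-\delta|T|}\E_pf_T$. The
function $f/\Gamma$ is increasing and $\delta$-global. Testing it against
$g=f/\alpha$ and using \eqref{eq:boolean} gives $\log(1/\Gamma)\le M/\lambda$.
A maximizing set $T$ therefore satisfies
\begin{equation}\label{eq:term}
 \log\frac1{\E_pf_T}+\delta|T|\le\frac M\lambda.
\end{equation}
Both summands are nonnegative, so both required bounds follow.
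\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) for $p\le1/2$]
For an even $k\ge2$ to be chosen, put $d=250k^3$, $\Lambda=(d^2k)^4$ and
$\delta=e^{-4\Lambda}$. Define
\[
 \Gamma(x)=\max_{T\subseteq x}e^{-\delta|T|}\E_pf_T,\qquad
 \phi=f/\Gamma,\qquad
 \psi^A(y)=e^{-\delta|A|}\max_{z\subseteq y}\phi(A\cup z).
\]
Each $\psi^A$ is increasing. If $z\subseteq y\cup B$ and $B'=z\cap B$, then
$A\cup B'\subseteq A\cup z\subseteq A\cup B'\cup y$. It follows that
\[
 \psi^A(y\cup B)\le\sum_{B'\subseteq B}e^{\delta|B'|}
 \frac{f_{A\cup B'}(y)}{\E_pf_{A\cup B'}}.
\]
The right side has mean $(1+e^\delta)^{|B|}$, so $\psi^A$ is $2$-global.

For cohesive $g$ on the lifted space, take $U,S,J$ from
Lemma~\ref{lem:conditional}. Put $A=Y_\xi\cap J$, and let $\psi$ be the
restriction of $\psi^A$ to subsets of $J^c$. This function is increasing and
$2$-global, and it is determined by $(U,Y_J,\xi_J)$. Also,
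$\phi(Y_\xi)\le e^{\delta|J|}\psi(Y_\xi\setminus J)$. Apply the Gibbs
inequality conditionally on $(Y,U,\xi_J)$, followed by
Lemmas~\ref{lem:smooth} and~\ref{lem:rows} with $\gamma(1)\le3$. This gives
\[
 \E_g\log\phi(Y_\xi)
 \le\delta\,\E|J|+2\Delta+\frac2k\,\E\log v_\psi^k(Y_{J^c})
 \le\frac Ck\,\cE(g).
\]
By \eqref{eq:lift} and \eqref{eq:boolean},
$\E_p[\log(1/\Gamma)\mid f=1]\le C_2M/k$ with $C_2$ absolute. Let $k$ be the
least even integer with $k\ge C_2\lambda/\varepsilon$. By Markov's inequality,
all but an $\varepsilon$ fraction of the accepted inputs contain a set $T$
satisfying \eqref{eq:term}. Let $h$ be the disjunction of all such terms. Its
width is at most $e^{4\Lambda}M$, and $\Lambda=O(k^{28})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $p>1/2$]
Write $p=1-(1-p')^b$ with $b$ an integer and $p'\le1/2$. Replace each variable
of $f$ by the disjunction of $b$ new variables, obtaining $F$. Since $p$ is a
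concave function of $p'$ that vanishes at zero,
\[
 M_{p'}(F)=M_p(f)\,\frac{d\log p}{d\log p'}\le M_p(f).
\]
Apply the theorem to $F$, and replace each term $T'$ by the set $T$ of blocks
that it meets. Then $|T|\le|T'|$ and $\E_pf_T=\E_{p'}F_{T'}$. Every input
containing $T'$ maps to an input containing $T$, so the covering bound is also
preserved.
\end{proof}

\begin{proof}[Proof of Conjecture~\ref{conj:kk}]
Theorem~\ref{thm:main}(i) with $\lambda=2L$ gives
$|T|\le Le^{2CL}\log(1/\alpha)$ and $\E_pf_T\ge\sqrt\alpha\ge\sqrt2\,\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We may assume that $f$ is nonconstant, so $M>0$. Work in the plain space, with
$d=1/p$ and $\delta=e^{-4\Lambda}$. Write $|Q|$ for the codimension of a
subcube $Q$. We first show that, for $\phi\ge0$ and a sufficiently large
absolute constant $C_3\ge8$,
\begin{equation}\label{eq:dense}
 \E_p[\phi\mid Q]\le e^{\delta|Q|}\ \text{ for all }Q
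 \quad\Longrightarrow\quad
 \E_g\log\phi\le\gamma\cE(g)\ \text{ for all }g,
\end{equation}
where $\gamma=C_3d^2/\Lambda$.

Maximize $\E_g\log\phi-\delta|Q|-\gamma\Theta(g)$ over subcubes $Q$ and
densities $g$ on $Q$, regarding $Q$ as a cube in its free coordinates. It
suffices to show that the maximum is nonpositive. A maximizing $g$ is cohesive,
so Theorem~\ref{thm:local} supplies $U,S,J$. Here each $h_U$ is constant, and
hence $\cE(g\mid U)=\cE(g\mid S)\le(1+C/\Lambda)\cE(g)$. Also,
$H(g\mid U)\ge H(g)$ by convexity. Put
\[
 X=\sum_U\sum_{i\in J}\cE_i(g^U).
\]
Condition on $U$ and then pass to the subcube obtained by fixing $\xi_J$. On
average, the second operation reduces the energy by exactly $X$. By the chain
rule and \eqref{eq:tv}, it reduces $H$ by at most $4dX$. It therefore reduces
$\Theta$ by at least $2X/3$. Maximality implies
\[
 \gamma\bigl(2X/3-C\cE(g)/\Lambda\bigr)\le\delta\,\E|J|
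 \le Cd\,e^{-\Lambda}\cE(g).
\]
Since $\gamma\ge1/\Lambda$, we get $X\le Cd\,\cE(g)/\Lambda$. Now
\eqref{eq:marginal} gives
\[
 H(g)\le H(g\mid U)=\E\sum_iD_i(U,\xi_{<i})
 \le\frac{Cd^2}\Lambda\cE(g)+4dX\le\frac\gamma2\cE(g)\le\gamma\Theta(g),
\]
provided $C_3$ is large. The Gibbs inequality gives
$\E_g\log\phi\le H(g)+\delta|Q|$, which proves \eqref{eq:dense}.

Take $\Lambda=C_3d^2\lambda/\varepsilon$, $\beta=e^{-M/\lambda}$ and
$w=M/(\lambda\delta)$. Let $A=f^{-1}(1)$, and start with $G=\emptyset$. Add a
subcube $Q$ to $G$ whenever $|Q|\le w$ and
\[
 \mu_p^n\bigl((A\cap Q)\setminus G\bigr)>\beta\,\mu_p^n(Q\setminus G).
\]
When the process stops, $h=\one_G$ is a DNF of width at most $w$, and
$\beta\mu_p^n(G)\le\alpha$. Put $\phi=\one_G+\beta^{-1}\one_{A\setminus G}$.
For $|Q|\le w$, the stopping condition gives $\E_p[\phi\mid Q]\le1$. For
$|Q|>w$, we have $\phi\le1/\beta\le e^{\delta|Q|}$. Thus \eqref{eq:dense}
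applies, and the choice $g=f/\alpha$ yields
$(M/\lambda)\Pr_p[h=0\mid f=1]\le\gamma M=\varepsilon M/\lambda$.
\end{proof}

\begin{remark}[Optimality of the trade-off]\label{rem:sharp}
We use the dual tribes function, as in \cite{KK,KL}. Let $p\le1/2$ and
$\lambda\ge18$. Choose $b$ so that $\eta=(1-p)^b$ satisfies
$\lambda/9-1\le\log(1/\eta)\le\lambda/9$. For even $N$, let $f$ accept when
each of $N$ disjoint blocks of size $b$ contains a one. Then
\[
 M=\frac{Nbp(1-p)^{b-1}}{1-\eta}\le4N\eta\log(1/\eta)\le\frac49N\eta\lambda.
\]
If $|T|\le N/2$, then $\E_pf_T\le e^{-N\eta/2}<e^{-M/\lambda}$. Every set with
the density required by Theorem~\ref{thm:main}(i) therefore has size greater
than $N/2\ge e^{\lambda/9-1}M/\lambda$.

At $p=1/2$, the same example applies to Theorem~\ref{thm:dense}. Suppose a DNF
$h$ of width at most $N/2$ covers half of $f$. For each covered input, choose a
satisfied term and $N/2$ blocks that it misses. Emptying any $j$ of these
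blocks preserves acceptance by $h$, and each resulting point has at most
$(2^b-1)^j$ preimages. Hence
\[
 \Pr_{1/2}[h=1]\ge\frac\alpha2\sum_j\binom{N/2}{j}(2^b-1)^{-j}
 =\frac\alpha2(1-\eta)^{-N/2},
\]
which exceeds $e^{M/\lambda}\alpha$ for large $N$.
\end{remark}

A natural common strengthening of our two theorems remains open. It asks
whether every increasing $f$, at every bias, has a monotone DNF $h$ of width
$e^{O(\lambda/\varepsilon)}M$ with $\Pr_p[h=0\mid f=1]\le\varepsilon$ and
$\Pr_p[h=1]\le e^{M/\lambda}\alpha$. Theorem~\ref{thm:main}(ii) controls the
density of $f$ in each term, but this alone does not control its density in
their union.

\appendix

\section{Two inequalities for global functions}\label{app:global}

\begin{proof}[Proof of Lemma~\ref{lem:lsi}]
By passing to $(1-t)\phi+t$ and letting $t\to0$, we may assume $\phi>0$.
Conditioning a bit to be zero increases a nonnegative expectation by a factor
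of at most two. Hence $\E_p[\phi\mid x_R]\le e^{|R|}$ for every assignment
$x_R$.

Let $\psi=\sum_S\psi_S$ be the $p$-biased Walsh expansion of a real function.
Write $\psi^2=\sum_R\Pi_R$, where $\Pi_R=\sum_{S\cap S'=R}\psi_S\psi_{S'}$. Fix
$x_R$, and take $L^2$ norms in the other variables. For disjoint
$A,A'\subseteq R^c$, the product $\psi_{R\cup A}\psi_{R\cup A'}$ is then a
multiple of the character indexed by $A\cup A'$. Orthogonality and the
Cauchy--Schwarz inequality give
\[
 \|\Pi_R\|^2\le\sum_{A\cap A'=\emptyset}2^{|A|+|A'|}
 \|\psi_{R\cup A}\|^2\|\psi_{R\cup A'}\|^2
 \le\Bigl(\sum_{A\subseteq R^c}2^{|A|}\|\psi_{R\cup A}\|^2\Bigr)^2.
\]
Apply Cauchy--Schwarz to $\sqrt\phi\,\Pi_R$, average over $x_R$, and sum over
$R$. We obtain
\[
 \E_p\bigl[\sqrt\phi\,\psi^2\bigr]
 \le\sum_S(2+\sqrt e)^{|S|}\,\E_p\psi_S^2\le\sum_S4^{|S|}\,\E_p\psi_S^2.
\]
Thus multiplication by $\sqrt\phi$ is at most $4^{\mathcal N}$ in the positive
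semidefinite order, where $\mathcal N\psi=\sum_S|S|\psi_S$. The logarithm
preserves this order on positive definite matrices \cite[Chapter~V]{Bhatia}, so
$\log\phi\preceq(2\log4)\mathcal N\preceq3\mathcal N$. Take $\psi=\sqrt g$.
Since $(\sqrt a-\sqrt b)^2\le\Psi(a,b)+\Psi(b,a)$,
\[
 \langle\psi,\mathcal N\psi\rangle
 =\frac12\sum_i\E\bigl(\psi(x)-\psi(x^{(i)})\bigr)^2\le\cE(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Monotonicity is clear. We first prove $\E v_\phi^k\le1$, using the replacement
method of \cite{KLLM,KLM}. Put $s^2=p(1-p)$,
$\zeta_i=d^{-1}\sum_a(Y_{i,a}-p)$, and $\rho=2ek/\sqrt d$. Then $\rho\le1/4$
and $k\rho^2\le1/2$. Expand $\sqrt\phi=\sum_Rc_R\prod_{i\in R}(x_i-p)$, so that
\[
 v_\phi=\sum_Rc_R\prod_{i\in R}\zeta_i,\qquad
 \sum_Rc_R^2s^{2|R|}=\E_p\phi\le1.
\]
In the expansion of $\E\zeta_i^j$ with $j\ge2$, a nonzero term involves at most
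$j/2$ distinct bits. Hence $|\E\zeta_i^j|\le s^2(j/\sqrt d)^j$. Let
$\epsilon_i$ be independent uniform signs. For real $a,b$, the bound
$\binom kjj^j\le(ek)^j$ gives
\begin{align*}
 \E(a+b\zeta_i)^k
 &\le a^k+s^2\sum_{j=2}^k2^{-j}|a|^{k-j}|\rho b|^j\\
 &\le a^k+s^2a^{k-2}(\rho b)^2+s^2(\rho b)^k
 \le\E(a+\rho sb\,\epsilon_i)^k+s^2\rho^kb^k.
\end{align*}
Apply this in each row. Then use Bonami's inequality
$\|\sum_Ra_R\prod_{i\in R}\epsilon_i\|_k^2\le\sum_R(k-1)^{|R|}a_R^2$
\cite[Chapter~9]{ODonnell}. The result is
\[
 \E v_\phi^k\le\sum_S(s^2\rho^k)^{|S|}N_S^{k/2},\qquad
 N_S=\sum_{R\subseteq S^c}c_{R\cup S}^2(k\rho^2s^2)^{|R|}.
\]
Let $\partial_S$ be the iterated difference operator in the coordinates of $S$.
Since $\phi$ is increasing and $2$-global,
\[
 \sqrt{N_S}\le\|\partial_S\sqrt\phi\|_2
 \le\sum_{A\subseteq S}(\E_p\phi_A)^{1/2}\le(1+e)^{|S|}\le4^{|S|}.
\]
Consequently,
\[
 \E v_\phi^k\le\sum_S(s^2\rho^k4^{k-2})^{|S|}N_S
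 =\sum_Rc_R^2s^{2|R|}\bigl(k\rho^2+\rho^k4^{k-2}\bigr)^{|R|}\le1.
\]

Applying this to $e^{-\delta|A|}\phi_A$ gives
$\|v_{\phi_A}\|_k\le e^{\delta|A|/2}$ for every $A\subseteq[n]$. Now let
$T\subseteq[n]\times[d]$ have $t_i$ elements in row $i$. For $A=\{i:t_i>0\}$,
monotonicity gives $v_\phi(Y\cup T)\le v_{\phi_A}(Y)$. Thus $v_\phi^k$ is
$k\delta$-global. Furthermore, adding $T$ raises the probability of selecting a
one in row $i$ by at most $t_i/d$, and does not raise the probability of
selecting a zero. Therefore
\[
 v_\phi(Y\cup T)\le\sum_{A\subseteq[n]}v_{\phi_A}(Y)\prod_{i\in A}\frac{t_i}d.
\]
The right side has $L^k$ norm at most $\prod_i(1+et_i/d)\le e^{|T|/k}$. Hence
$v_\phi^k$ is also $1$-global.
\end{proof}

\end{document}
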